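\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem*{remark}{Remark}
\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\mix}{\mathrm{mix}}
\newcommand{\Enc}{\mathrm{Enc}}
\newcommand{\Dec}{\mathrm{Dec}}
\newcommand{\live}{\mathrm{live}}
\newcommand{\decoy}{\mathrm{decoy}}
\newcommand{\one}{\mathbf{1}}

\title{Parallel Repetition For Multi-Round Multi-Prover Games}
\author{Claude}
\date{Autonomous unpublished manuscript}

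\begin{document}
\maketitle

\begin{abstract}
We prove that Raz's parallel repetition theorem fails for two provers as soon as the game has a second round. For all $p\in(0,1)$, $\eta>0$ and $n$, we construct a 2-prover 2-round game, with a non-adaptive verifier, $O_\eta(1)$ answer bits and $O_\eta(\log n)$ question bits, such that the values of the game and of its $n$-fold parallel repetition both lie in $[p-\eta,p+\eta]$.

We also show that a simple change restores parallel repetition. In the \emph{mixed} version of a game, with probability $1/2$ the verifier runs an independent copy of itself with each prover, and accepts. Consider any $k$-prover $r$-round game with $\ell$ answer bits, in which the questions to a prover do not depend on the answers of the other provers.

\paragraph{Classical Provers:} If the value is at most $1-\epsilon$, then the $n$-fold repetition of the mixed game has value at most $2\exp(-\Omega(\epsilon^3n/(k^2\ell)))$. The bound depends neither on the questions nor on the number of rounds.

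\paragraph{Entangled Provers:} If the entangled value is at most $1-\epsilon$, then the $n$-fold repetition of the mixed game has entangled value $O(\epsilon^{-1}(k^2r^2\ell/n)^{1/3})$.
\end{abstract}

\tableofcontents

\section{Introduction}

In a $k$-prover $r$-round game $\G$, a verifier holds a separate conversation with each of $k$ provers, who cannot talk to one another. In every round, each prover receives a question and returns an answer. At the end, the verifier accepts or rejects. The value $\val(\G)$ is the largest acceptance probability that the provers can achieve. This is the original model of multi-prover proofs \cite{BGKW88}.

The $n$-fold parallel repetition $\G^{\otimes n}$ runs $n$ independent copies of $\G$ within the same $r$ rounds, and accepts if all copies accept. Whether this reduces the value is a question that goes back to \cite{FRS94}. For two provers and one round, Raz's theorem \cite{Raz98}, in the form given by Holenstein \cite{Hol09}, states that
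\begin{equation}\label{eq:raz}
\val(\G)\le 1-\epsilon\quad\Longrightarrow\quad \val(\G^{\otimes n})\le \exp(-\Omega(\epsilon^3n/\ell)),
\end{equation}
where $\ell$ is the answer length. Feige and Verbitsky \cite{FV02} showed that a dependence on $\ell$ is necessary. The bound does not depend on the number of questions. Applications to PCPs rely on this, since it lets a constant number of repetitions handle a game of any size.

Beyond two classical provers and one round, the following is known.
\begin{enumerate}
\item For one prover and any number of rounds, $\val(\G^{\otimes n})=\val(\G)^n$ \cite[Appendix C]{Gol99}.
\item For many provers and one round, every fixed game with value below 1 has repeated value tending to 0 \cite{Ver96}. Better rates are known for connected games \cite{DHVY17}, playerwise connected games \cite{GHMRZ22}, XOR games \cite{BM26}, and other classes \cite{BBKLMM25,LLM26}. These rates depend on the question distribution.
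\item For two entangled provers and one round, polynomial decay \cite{Yue16} was recently improved to exponential decay; see \cite{Ope26,Jai26} and the references there.
\item One-round games can be modified so that they repeat well, by adding confusion rounds \cite{FK00,KV11} or anchors \cite{BVY17}.
\end{enumerate}

Games with several provers \emph{and} several rounds have remained open; see the discussion in \cite[Section 6.5.1]{VW16}. A non-adaptive game can be viewed as a one-round game with $kr$ players, so \cite{Ver96} applies to it, at a rate that depends on the number of questions. We know of no earlier bound like \eqref{eq:raz} for this model, and of no earlier counterexample.

One restriction on the verifier is needed for the question to be interesting.

\begin{example}\label{ex:relay}
Two provers are shown independent bits $b$ and $c$, which equal 1 with probability $1/2$ and $3/4$ respectively. If $b=1$, Prover~1 also gets a random bit, which Prover~2 must output in the second round. If $c=1$, the verifier passes one bit from Prover~1 to Prover~2. The value is $15/16$. In the repeated game the provers pool the passed bits, and the value tends to 1.
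\end{example}

This is an effect of amortized communication; see \cite{AHL26,Sur26} for repetition with communicating provers. We exclude it. \emph{Throughout the paper, the questions to a prover may depend on the verifier's coins and on that prover's own earlier answers, but not on the answers of other provers.} A game is \emph{non-adaptive} if the questions depend on the coins alone.

\subsection{Our Results}

We settle the question in the negative, already for two provers, two rounds and a non-adaptive verifier.

\begin{theorem}\label{thm:main}
For every $\eta>0$ there is a constant $C$ with the following property. For all $p\in(0,1)$ and $n\ge2$, there is a non-adaptive 2-prover 2-round game $\G$, with answer length at most $C$ and question length at most $C\log n$, such that
\[p-\eta\le\val(\G^{\otimes n})\le\val(\G)\le p+\eta .\]
\end{theorem}

Thus there is no bound tending to 0, however slowly, in terms of $\val(\G)$, $\ell$ and $n$ alone. Even a number of repetitions that is polynomial in the size of the game can leave the value essentially unchanged. The game depends on $n$, so there is no conflict with \cite{Ver96}.

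We complement Theorem~\ref{thm:main} with two positive results. Both concern the following modification, which for two provers and one round is essentially that of Feige and Kilian \cite{FK00}.

\begin{definition}[Mixed game]\label{def:mix}
In the game $\G_\mix$, the verifier secretly tosses a fair coin. On heads the game is \emph{live}, and the verifier plays $\G$. On tails the game is a \emph{decoy}: the verifier runs $k$ independent copies of the verifier of $\G$, questions Prover $j$ as the $j$th copy does, and accepts.
\end{definition}

We have $\val(\G_\mix)=(1+\val(\G))/2$, and the same holds for the entangled value $\val^*$. The numbers of provers and rounds, the message lengths, and perfect completeness are all preserved.

All three proofs use an idea of Girish, Holmgren, Mittal, Raz and Zhan \cite[Section 6]{GHMRZ22}. To study one coordinate of a playerwise connected game, they replace its question distribution by the product of its marginals. The players can then be examined one at a time, each conditioned only on its own part of a product event $E$. The conclusions are transferred back to the true distribution at a cost of $1/P(E)$. We find that this method can be carried out round by round, because it only ever looks at one prover's conversation.

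\paragraph{Techniques:} For Theorem~\ref{thm:main}, we start from a one-round game with long answers, in the style of \cite{FV02}. We use the second round to check those answers with a PCP of proximity \cite{BGHSV06,DR06}. The method of \cite{GHMRZ22} then shows that the short first-round answers of each prover come from a long answer that depends only on that prover's question.

\subsubsection{Classical Provers}

\begin{theorem}\label{thm:classical}
Let $\G$ be a $k$-prover game with any number of rounds, answer length $\ell$, and $\val(\G)\le1-\epsilon$. Then for every $n$,
\[\val(\G_\mix^{\otimes n})\le 2\exp\Big(-\frac{\epsilon^3n}{10^4k^2\ell}\Big).\]
\end{theorem}

For constant $k$ this matches \eqref{eq:raz}. By Theorem~\ref{thm:main}, it is false without mixing.

\paragraph{Techniques:} A loss of $1/P(E)$ would give only polynomial decay. We avoid it by writing the error of each prover as a bounded function that, given the prover's own data, is nearly independent of whether the coordinate is live. The round-by-round sampling, and its analysis by relative entropy, follow work on single-prover arguments \cite{HPWP10,CP15}. Haitner's random termination \cite{Hai09} is a related modification in that setting.

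\subsubsection{Entangled Provers}

\begin{theorem}\label{thm:quantum}
Let $\G$ be a $k$-prover $r$-round game with answer length $\ell$ and $\val^*(\G)\le1-\epsilon$. Then for every $n$,
\[\val^*(\G_\mix^{\otimes n})\le\frac{11}{\epsilon}\Big(\frac{k^2r^2\ell}{n}\Big)^{1/3}.\]
\end{theorem}

Kempe and Vidick \cite{KV11} proved polynomial decay with confusion rounds for two entangled provers and one round. Theorem~\ref{thm:quantum} allows any number of provers and rounds. We do not prove exponential decay in this setting.

\paragraph{Techniques:} As in \cite{JPY14}, small mutual information is turned into a local unitary by Uhlmann's theorem. We do this once for each prover and each round.

\section{Overview}

\subsection{Organization}
Section~\ref{sec:prelim} contains definitions and the known results that we use. Theorems~\ref{thm:main}, \ref{thm:classical} and \ref{thm:quantum} are proved in Sections~\ref{sec:counter}, \ref{sec:classical} and \ref{sec:quantum}, which can be read independently.

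\subsection{Two Provers And Two Rounds}
Consider a one-round game with independent questions $u,v$. Each prover must output a list of $n$ questions that contains its own, and the two lists must satisfy a fixed random relation of density $p$. In a single copy the provers cannot do much better than $p$. In $n$ copies, each prover can use the list of its $n$ questions in every copy, and they win everything with probability about $p$. Raz's theorem is not violated, because the answers are long.

We shorten the answers. In the first round, each prover gets its question and reveals a few bits of an encoding of its list. In the second round, both provers are told $(u,v)$, and they prove that the encoded lists are acceptable. In the repeated game, both provers now know both lists, so they can agree on the proofs. In a single game, the information arrives too late to change the lists.

\subsection{Mixed Games}
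Condition on the provers' answers in a few coordinates. Consider a decoy coordinate. There, a prover's questions are private randomness, so the chain rule shows that they have little effect on the answers we conditioned on. This remains true in each round, given everything the prover has seen so far. Hence the prover can produce those answers first, and insert the questions of the coordinate afterwards, as they arrive.

This statement involves only one prover, and one prover's questions have the same distribution in live and decoy coordinates. So it also holds in a live coordinate, up to a small additive error. This suffices for Theorems~\ref{thm:main} and \ref{thm:quantum}. For Theorem~\ref{thm:classical} we need the error to be small relative to an exponentially unlikely event, which takes one more use of the chain rule.

\section{Preliminaries}\label{sec:prelim}

\subsection{Probability Distributions}
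Entropy, mutual information $I$ and relative entropy $D$ use natural logarithms. In particular, a $b$-bit variable has entropy at most $b$. The \emph{distance} between distributions is total variation distance, and between quantum states it is trace distance. We write $(z)_+=\max\{z,0\}$. We use the chain rule and the following standard facts.

\begin{fact}\label{fact:info}
\begin{enumerate}
\item (Pinsker) The distance between $P'$ and $P$ is at most $\sqrt{D(P'\Vert P)/2}$.
\item If $P=P_1\times\dots\times P_N$, then $\sum_hD(P'_h\Vert P_h)\le D(P'\Vert P)$, where $P'_h$ are the marginals of $P'$.
\item If $Y_1,\dots,Y_N$ are independent, then $\sum_hI(Y_h;S)\le I(Y_1\cdots Y_N;S)$. Here $S$ may be quantum.
\item For an event $E$, we have $D(P(\cdot|E)\Vert P)=\ln(1/P(E))$. For any variable $R$, we have $\E[\ln(1/P(E|R))\mid E]\le\ln(1/P(E))$.
\end{enumerate}
\end{fact}

\subsection{Multi-Round Games}

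\begin{definition}
In a $k$-prover $r$-round game, the verifier draws coins $\omega$ from a distribution $Q$ on a finite set. The coins determine a \emph{script} $X^j$ for each prover $j$. The script is a function that maps the prover's answers so far to its next question. After $r$ rounds, the verifier evaluates a predicate of $\omega$ and all the answers. The \emph{answer length} $\ell\ge1$ is the total number of bits sent by all provers in all rounds. We write $Q^j$ for the distribution of $X^j$.
\end{definition}

A classical strategy maps the questions received so far to the next answer. Shared and private randomness do not increase the value. In an entangled strategy the provers share a finite-dimensional pure state. In each round, a prover measures its part, in a way that depends on its conversation so far. The supremum of the acceptance probability over such strategies is $\val^*$.

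In $\G^{\otimes n}$, each prover receives the $n$ questions of a round together. We call the copies \emph{coordinates}. We write $W_i$ for the event that coordinate $i$ is won, $W_J=\bigcap_{i\in J}W_i$, and $W=W_{[n]}$. The provers can simulate all coordinates but one with shared randomness, so $\val(\G^{\otimes n})\le\val(\G)$.

\subsection{Previously Known Results}

We need PCPs of proximity, with the verifier's test written as a 3-CNF in the usual way.

\begin{theorem}[\cite{BGHSV06,DR06}]\label{thm:pcpp}
There is a constant $\epsilon_0>0$ with the following property. For every circuit $\Phi$ of size $s$, there is a 3-CNF $\varphi$ with $\mathrm{poly}(s)$ clauses, over the inputs of $\Phi$ and auxiliary variables, such that:
\begin{enumerate}
\item Every input accepted by $\Phi$ extends to an assignment satisfying $\varphi$.
\item If an assignment violates less than an $\epsilon_0$ fraction of the clauses, then its input part is within relative Hamming distance $1/100$ of an input accepted by $\Phi$.
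\end{enumerate}
\end{theorem}

For Section~\ref{sec:quantum}, let $F(\sigma,\sigma')=\Vert\sqrt\sigma\sqrt{\sigma'}\Vert_1$ be the fidelity. The distance between $\sigma$ and $\sigma'$ is at most $\sqrt{1-F^2}$, and $1-F^2\le D(\sigma\Vert\sigma')$. Uhlmann's theorem says that for two pure states on registers $\mathsf{PO}$, some unitary on $\mathsf P$ makes their overlap equal to the fidelity of their reduced states on $\mathsf O$.

\subsection{Some Results On Multi-Round Games}

\begin{lemma}\label{lem:rect}
Fix a strategy of one prover in a repeated game, and suppose its scripts are independent across coordinates (some may be constant). Condition on its conversation in all coordinates before round $t$. Then the scripts are still independent. The script in coordinate $h$ has its original distribution, conditioned on being consistent with the conversation in coordinate $h$. For an entangled prover, the scripts are also independent of the other provers' registers, provided those provers have not acted.
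\end{lemma}
\begin{proof}
Given the scripts, the probability of a conversation is a product of consistency indicators, one for each coordinate, times a factor that depends only on the conversation. The resulting state of the other registers also depends only on the conversation.
\end{proof}

\begin{lemma}\label{lem:J}
For any events $W_1,\dots,W_n$ and any $1\le m\le n$, there is a set $J$ with $|J|<m$ and $\E_{i\notin J}P(W_J\setminus W_i)\le1/m$.
\end{lemma}
\begin{proof}
Choose distinct $i_1,\dots,i_m$ at random. The events $W_{\{i_1,\dots,i_{s-1}\}}\setminus W_{i_s}$ are disjoint. So for some $s$, the expected probability of the $s$th event is at most $1/m$. Fix the best choice of $i_1,\dots,i_{s-1}$.
\end{proof}

\section{Two Provers And Two Rounds}\label{sec:counter}

We derive Theorem~\ref{thm:main} from two statements. Say that a 2-prover one-round game $\B$ has \emph{size} $s$ if its question pair $x=(u,v)$ and each of its answers $a,b$ have at most $s$ bits, and its predicate $V(x,a,b)$ has a circuit of size $s$.

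\begin{proposition}\label{prop:reduce}
For every $\eta>0$ and every game $\B$ of size $s\geq 2$, there is a non-adaptive 2-prover 2-round game $\G$ with answer length $O_\eta(1)$ such that
\[\val(\G)\le\val(\B)+\eta,\qquad \val(\G^{\otimes n})\ge\val(\B^{\otimes n})\ \text{ for all }n.\]
The questions of $\G$ are longer than the question pair of $\B$ by at most $O_\eta(\log s)$ bits.
\end{proposition}

\begin{lemma}\label{lem:base}
For all $p,\eta\in(0,1)$ and $n\ge2$, there is a game $\B$ of size $\mathrm{poly}(n/\eta)$ and question length $O(\log(n/\eta))$, such that $\val(\B)\le p+\eta$ and $\val(\B^{\otimes n})\ge p-\eta$.
\end{lemma}

Lemma~\ref{lem:base} is a version of the example of \cite{FV02} with a small circuit. We prove it in Appendix~\ref{app:base}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Assume $\eta<1$, and apply Lemma~\ref{lem:base} and then Proposition~\ref{prop:reduce}, both with $\eta/2$.
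\end{proof}

In the rest of this section we prove Proposition~\ref{prop:reduce}.

\subsection{A Single Trial}

Fix a linear code $\Enc$ with $s$-bit messages, length $O(s)$ and relative distance at least $1/4$. Let $\Dec$ return the message of a nearest codeword. Let $\Phi$ be a circuit of size $\mathrm{poly}(s)$ that accepts exactly the triples $(\Enc(x),\Enc(a),\Enc(b))$ with $V(x,a,b)=1$. Let $\varphi$ be the formula given by Theorem~\ref{thm:pcpp}, and let $\Z_0,\Z_1,\Z_2$ be its three blocks of input variables. Note that $\varphi$ does not depend on $x$.

A \emph{trial} for $x$ is the following two-round test. In the first round, the verifier picks independent uniform $\alpha\in\Z_1$ and $\beta\in\Z_2$. It sends $\alpha$ to Prover~1 and $\beta$ to Prover~2, and each returns a bit. In the second round, it runs one of five checks, chosen uniformly.
\begin{enumerate}
\item Send a random clause to Prover~1, who returns three bits. Send the variable in a random position of the clause to Prover~2. Check that the three bits satisfy the clause and agree with Prover~2 at that position.
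\item Send a random $z\in\Z_0$ to Prover~2. Check that the answer is $\Enc(x)_z$.
\item Send $\alpha$ to Prover~2. Check that the answer equals the first answer of Prover~1.
\item Send $\beta$ to Prover~1. Check that the answer equals the first answer of Prover~2.
\item Send a fresh random $z\in\Z_2$ to both provers. Check that the answers agree.
\end{enumerate}
The provers are not told which check is run, and a prover who is not queried gets $\bot$. Prover~1 sends at most four bits in total, and Prover~2 at most two. The distribution of the queries does not depend on $x$.

A deterministic strategy for a trial includes \emph{first-round tables} $f\in\{0,1\}^{\Z_1}$ and $g\in\{0,1\}^{\Z_2}$. Put $\theta=\frac1{15}\min\{\epsilon_0,\frac1{100}\}$.

\begin{lemma}\label{lem:trial}
If $V(x,\Dec f,\Dec g)=0$, then the trial for $x$ rejects with probability at least $\theta$.
\end{lemma}
\begin{proof}
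Let $e_1,\dots,e_5$ be the rejection probabilities of the five checks, and suppose their average is less than $\theta$. Let $\pi^1_\alpha$ and $\pi^2_\beta$ be the assignments to the variables of $\varphi$ given by the provers' second answers, after first queries $\alpha$ and $\beta$. On average over $\beta$:
\begin{itemize}
\item $\pi^2_\beta$ violates at most a $3e_1$ fraction of the clauses.
\item On $\Z_0$, its relative distance from $\Enc(x)$ is $e_2$.
\item On $\Z_1$, its relative distance from $f$ is $e_3$.
\item On $\Z_2$, its relative distance from $g$ is at most $e_4+e_5$. This follows from the triangle inequality through $\pi^1_\alpha$, for a random $\alpha$.
\end{itemize}
The four bounds sum to less than $15\theta$. So for some $\beta$, all four quantities are less than $\min\{\epsilon_0,1/100\}$. By Theorem~\ref{thm:pcpp}, there are $x',a,b$ with $V(x',a,b)=1$ such that the three blocks of $\pi^2_\beta$ are within $3/100$ of $\Enc(x')$, $\Enc(a)$ and $\Enc(b)$. Then $\Enc(x),f,g$ are within $4/100<1/8$ of these codewords. Hence $x=x'$, $\Dec f=a$ and $\Dec g=b$, a contradiction.
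\end{proof}

\subsection{The Game}

Let $m=\lceil16/(\theta\eta)\rceil$, $M=m^3$ and $N=m^5+M+m$. The verifier of $\G$ draws one question pair $x=(u,v)$ from $\B$. It runs $N$ trials for this same $x$ in parallel, each independently mixed as in Definition~\ref{def:mix}. In the first round it also sends $u$ to Prover~1 and $v$ to Prover~2. In the second round it also sends $x$ to both. It accepts if all live trials accept. The message lengths are as claimed.

\begin{claim}\label{cl:complete}
$\val(\G^{\otimes n})\ge\val(\B^{\otimes n})$.
\end{claim}
\begin{proof}
Fix an optimal deterministic strategy for $\B^{\otimes n}$. In the first round, Prover~1 computes its answers $a_1,\dots,a_n$ from $u_1,\dots,u_n$, and uses the table $\Enc(a_i)$ in coordinate $i$. Prover~2 uses $\Enc(b_i)$ in the same way. In the second round both know all of $x_1,\dots,x_n$, and hence all $a_i$ and $b_i$. Whenever $V(x_i,a_i,b_i)=1$, they both answer coordinate $i$ from the lexicographically first satisfying assignment that extends $(\Enc(x_i),\Enc(a_i),\Enc(b_i))$. Every trial in that coordinate then accepts, for all coins of the verifier.
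\end{proof}

\subsection{Completing The Proof}

It remains to show that $\val(\G)\le\val(\B)+\eta$. Fix a deterministic strategy. In this subsection $W_h$ is the event that trial $h$ accepts, and $W$ is the event that all trials accept. Take $J$ from Lemma~\ref{lem:J}.

Choose distinct $i_1,\dots,i_M\notin J$ at random, and a uniform $\tau\in[M]$. Put $K=\{i_1,\dots,i_{\tau-1}\}$ and $i=i_\tau$. Let $R$ specify which trials are live, together with the verifier's coins in every trial that is live or belongs to $J\cup K$. Let $R_{-i}$ omit trial $i$. The triple $\Sigma=(K,i,R_{-i})$ is independent of $x$ and of the coins of trial $i$.

Fix one prover, and define:
\begin{itemize}
\item $w$, its pair of queries in trial $i$, and $A,A'$, its two answers there;
\item $U$, its first-round answers in the trials of $K$;
\item $S$, all of its answers in the trials of $J$.
\end{itemize}
For fixed $x$ and $\Sigma$, let $p$ be the joint distribution of these variables. It is the same whether trial $i$ is live or a decoy. Define
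\[\hat p(w,U,S,A,A')=p(w)\,p(U)\,p(S|U)\,p(A|U,w)\,p(A'|w,U,S,A),\]
where an undefined conditional distribution is replaced by a fixed default answer.

\begin{claim}\label{cl:close}
On average over $x$ and $\Sigma$, the distance between $p$ and $\hat p$ is at most $\gamma:=\sqrt5/m$.
\end{claim}
\begin{proof}
Expanding $p$ in the order $w,U,A,S,A'$ gives
\[D(p\Vert\hat p)=I_p(w;U)+I_p(w,A;S\mid U).\]
Trial $i$ is a decoy with probability $1/2$, independently of $x$ and $\Sigma$. So we may bound each term on the event that $i$ is a decoy, losing a factor of 2.

For the first term, fix $x$, $K$ and $R$. The prover's queries in the decoy trials outside $J\cup K$ are independent. By Fact~\ref{fact:info}, their mutual informations with $U$ sum to at most $M$. The index $i$ is uniform outside $J\cup K$. So the first term averages to at most $2M/(N-m-M)=2/m^2$.

For the second term, fix $x$ and $i_1,\dots,i_M$. Let $R^0$ be the variable $R$ for $K=\emptyset$. Let $Z_h$ consist of the coins of trial $i_h$ and the prover's first answer in it. By the chain rule,
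\[\sum_{h=1}^MI(Z_h;S\mid R^0,Z_{<h})\le 4m.\]
The variables $(R^0,Z_{<\tau})$ carry the same information as $(R,U)$, and $Z_\tau$ determines $(w,A)$. So the second term averages to at most $8m/M=8/m^2$. Pinsker's inequality and Jensen's inequality finish the proof.
\end{proof}

Given $x$, $\Sigma$ and the coins of trial $i$, the variables $(U,S,A,A')$ of the two provers are independent. Each tuple is distributed as that prover's $p(\cdot|w)$. Let $\hat P$ be the experiment in which both provers use $\hat p(\cdot|w)$ instead. Replacing one prover at a time shows that $\hat P$ is within distance $2\gamma$ of the real experiment $P$. The events $W_J$ and $W_i$ are defined in both experiments.

Under $\hat p$, the pair $(U,S)$ is independent of $w$. So in $\hat P$ each prover can first sample $U$ and $S$, and then sample a complete deterministic strategy for trial $i$, before the coins of that trial are tossed.

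The variables $U$ and $A$ are first-round answers. For Prover~1, the distributions $p(U)$ and $p(A|U,w)$ therefore depend only on $u$, $\Sigma$ and the first query in $w$. Hence its first-round table $f$ can be sampled from $u$ and $\Sigma$ alone. Likewise, $g$ can be sampled from $v$ and $\Sigma$ alone. So $(\Dec f,\Dec g)$ is a strategy for $\B$ with shared randomness $\Sigma$. The event $H$ that $V(x,\Dec f,\Dec g)=1$ thus has $\hat P(H)\le\val(\B)$.

Both $H$ and $W_J$ are determined before the coins of trial $i$ are tossed. If $H$ fails, then by Lemma~\ref{lem:trial} that trial is live and rejects with probability at least $\theta/2$. Therefore
\[\frac\theta2\big(P(W)-2\gamma-\val(\B)\big)\le\frac\theta2\,\hat P(W_J\setminus H)\le\hat P(W_J\setminus W_i)\le\frac1m+2\gamma .\]
This gives $P(W)\le\val(\B)+16/(\theta m)\le\val(\B)+\eta$, and proves Proposition~\ref{prop:reduce}.\qed

\begin{remark}
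The dependence of the predicate on hidden coins is not essential. The verifier may instead accept only when it would accept for all coins consistent with the questions. This cannot increase the value, and it does not affect the proof of Claim~\ref{cl:complete}.
\end{remark}

\section{Mixed Games With Classical Provers}\label{sec:classical}

Fix a game $\G$ as in Theorem~\ref{thm:classical}. The main lemma is the following.

\begin{lemma}\label{lem:main}
Fix a deterministic strategy for $\G_\mix^{\otimes N}$. For each $j$, let $E^j$ be an event determined by the conversation of Prover $j$. Let $E=\bigcap_jE^j$, and write $P(E)=e^{-\delta N}>0$. Then
\[\E_{i\in[N]}P(\neg W_i\mid E)\ge\epsilon/2-7k\sqrt\delta .\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:classical}]
We follow the usual reduction \cite{Raz98,Hol09}. Let $m=\lfloor\epsilon^2n/(2500k^2\ell)\rfloor$. It suffices to show that $P(W)\le(1-\epsilon/4)^m$ for every deterministic strategy. Suppose this fails.

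Start with $J=\emptyset$. While some $i\notin J$ has $P(W_i|W_J)\le1-\epsilon/4$, add it to $J$. The process stops with $|J|<m$. At that point $P(\neg W_i|W_J)<\epsilon/4$ for all $i\notin J$, and $P(W_J)\ge2^{-m}$.

Let $Z$ be the verifier's coins in $J$, and let $S$ be the answers in $J$. Together they determine $W_J$. Once $Z$ is fixed, the provers have a strategy for the other $N=n-|J|\ge n/2$ coordinates, and each event $S=s$ has the form required in Lemma~\ref{lem:main}. By Jensen's inequality,
\[\E\Big[\ln\frac1{P(S|Z)}\ \Big|\ W_J\Big]\le\ln\frac{2^{\ell m}}{P(W_J)}\le(\ell+1)m\ln2 .\]
Averaging Lemma~\ref{lem:main} over $(Z,S)$ given $W_J$, we get
\[\E_{i\notin J}P(\neg W_i|W_J)\ge\epsilon/2-7k\sqrt{2.8\,\ell m/n}\ge\epsilon/4,\]
a contradiction.
\end{proof}

We now prove Lemma~\ref{lem:main}. Let $B_h\in\{\live,\decoy\}$ be the type of coordinate $h$. For the analysis, \emph{mark} each coordinate with probability $1/2$, independently of everything else. Let $F$ be the set of marked decoys. The dependency breaking variable $R$ consists of $F$ and all scripts in the coordinates outside $F$. Given $R$, the scripts in $F$ are independent across both coordinates and provers. Let $R_{-i}$ omit coordinate $i$. For a value $\rho$ of $R_{-i}$, let $P_\rho$ denote $P$ conditioned on $R_{-i}=\rho$ and $i\in F$.

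In this section $X^j$ is the vector of all scripts of Prover $j$. Let $Y^j_t$ be its vector of questions in round $t$, with $i$th entry $Y^j_{t,i}$. The questions $Y^j=(Y^j_1,\dots,Y^j_r)$ determine the prover's whole conversation. On the event $E$, define
\[L^j_i=\prod_{t=1}^r\frac{P_\rho(E^j\mid Y^j_{<t},Y^j_{t,i})}{P_\rho(E^j\mid Y^j_{<t})}\quad\text{at }\rho=R_{-i},\qquad\qquad g^j_i=\Big(1-\frac1{L^j_i}\Big)_+ .\]
These are defined whether or not $i\in F$, and $L^j_i>0$. The scripts of the other provers do not affect the probabilities in this product. Hence \emph{$g^j_i$ is a function of $X^j$ and $F\setminus\{i\}$, with values in $[0,1]$.}

\subsection{Embedding A Single Game}

Given $i$ and $\rho$, the \emph{simulation} for Prover $j$ works as follows. In round $t$, it receives the question $y_{t,i}$ from outside. It samples the remaining questions $y_{t,-i}$ from $P_\rho(\,\cdot\mid E^j,y_{<t},y_{t,i})$, and returns the $i$th answer of its strategy. If the conditioning is impossible, it continues arbitrarily.

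\begin{claim}\label{cl:embed}
Let $a_i=P(B_i=\live\mid E)$ and $b_i=1-a_i$. Then
\[P(\neg W_i\mid E)\ge\epsilon a_i-|a_i-b_i|-\sum_j\E\big[\one_{B_i=\live}\,g^j_i\mid E\big].\]
\end{claim}
\begin{proof}
If $a_i$ or $b_i$ is zero, the right side is at most 0. Otherwise, consider the following strategy for $\G$. The provers use shared randomness to sample $\rho$ from the distribution of $R_{-i}$ given $E$ and $i\in F$. Then each runs its simulation. This strategy loses with probability at least $\epsilon$.

Let $\nu$ be the resulting distribution of $(\rho,\omega,y^1,\dots,y^k)$, where $\omega$ denotes the coins of $\G$. Let $\mu$ be the distribution of $(R_{-i},\omega_i,Y^1,\dots,Y^k)$ given $E$ and $B_i=\live$. By Lemma~\ref{lem:rect}, at every point in the support of $\mu$,
\[\mu=\frac{P(\rho)\,Q(\omega)}{2a_iP(E)}\prod_j\prod_tP_\rho(y^j_{t,-i}\mid y^j_{<t}).\]
The provers sample $\rho$ with probability $P(\rho)\prod_jP_\rho(E^j)/(2b_iP(E))$. By Bayes' rule and Lemma~\ref{lem:rect}, the simulation of Prover $j$ makes its choices with probability
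\[\prod_tP_\rho(y^j_{t,-i}\mid y^j_{<t})\,\frac{P_\rho(E^j\mid y^j_{\le t})}{P_\rho(E^j\mid y^j_{<t},y^j_{t,i})}=\frac{\prod_tP_\rho(y^j_{t,-i}\mid y^j_{<t})}{P_\rho(E^j)\,L^j_i}.\]
Here the product telescopes, and $P_\rho(E^j\mid y^j_{\le r})=1$. Thus $\nu/\mu=(a_i/b_i)\prod_j(1/L^j_i)$ on the support of $\mu$. The distance between $\mu$ and $\nu$ is
\[\E_\mu(1-\nu/\mu)_+\le(1-a_i/b_i)_++\sum_j\E_\mu g^j_i .\]
So under $\mu$, coordinate $i$ is lost with probability at least $\epsilon$ minus this quantity. Multiply by $a_i$, and use $a_i(1-a_i/b_i)_+\le|a_i-b_i|$.
\end{proof}

\subsection{Decoy Coordinates}

\begin{claim}\label{cl:decoy}
For each $j$, we have $\E_{i\in[N]}\E[\one_{B_i=\decoy}\,g^j_i\mid E]\le\sqrt{2\delta}$.
\end{claim}
\begin{proof}
Fix a value of $R$ with $P(E|R)>0$, and condition on it. The provers are now independent, so $Y^j$ has the same distribution given $E$ as given $E^j$. For $i\in F$, put $\kappa_i=\E[\ln L^j_i\mid R,E]$. By Bayes' rule, the $t$th factor of $L^j_i$ equals
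\[\frac{P(Y^j_{t,i}\mid R,Y^j_{<t},E^j)}{P(Y^j_{t,i}\mid R,Y^j_{<t})}.\]
By Lemma~\ref{lem:rect}, the entries of $Y^j_t$ are independent given $R$ and $Y^j_{<t}$. Applying Fact~\ref{fact:info} in each round and the chain rule across rounds gives
\[\sum_{i\in F}\kappa_i\le\ln\frac1{P(E^j|R)}\le\ln\frac1{P(E|R)} .\]

Now run the simulation of Prover $j$ for coordinate $i\in F$ against a script drawn from $Q^j$. The distribution of $Y^j$ given $R$ and $E^j$ has density $L^j_i$ with respect to the simulated one, on its support. Their relative entropy is therefore $\kappa_i$, and their distance is $\E[g^j_i\mid R,E]$. By Pinsker's inequality, $\E[g^j_i\mid R,E]\le\sqrt{\kappa_i/2}$.

Sum over $i\in F$ and average over $R$ given $E$. By Cauchy--Schwarz and Fact~\ref{fact:info},
\[\E_{i\in[N]}\E[\one_{i\in F}\,g^j_i\mid E]\le\sqrt{\delta/2}.\]
The mark of $i$ is independent of $E$, $B_i$ and $g^j_i$. So replacing $\one_{i\in F}$ by $\one_{B_i=\decoy}$ doubles the left side.
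\end{proof}

\subsection{Live Coordinates}

Define
\[\Delta^j_i=\E\Big[\,\big|2P(B_i=\live\mid E,X^j,F\setminus\{i\})-1\big|\ \Big|\ E\Big].\]

\begin{claim}\label{cl:transfer}
For each $j$, we have $\E_{i\in[N]}\Delta^j_i\le2\sqrt\delta$.
\end{claim}
\begin{proof}
Under $P$, the vector $B$ is uniform and independent of $X^j$, since a script has distribution $Q^j$ in both types of coordinate. Work under $P(\cdot|E)$ from now on. By Fact~\ref{fact:info}, the expected relative entropy of $B$ given $X^j$, with respect to the uniform distribution, is at most $\delta N$.

Let $d_s$ be the expected relative entropy of $B_i$ given $(X^j,B_T)$, with respect to the uniform distribution. Here $i$ is random, and $T$ is a random set of $s$ other coordinates. The chain rule in a random order gives $d_0+\dots+d_{N-1}\le\delta N$. By convexity, $d_s$ is non-decreasing in $s$. Hence $d_s\le\delta N/(N-s)$.

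Let $T$ be the set of marked coordinates other than $i$. It is independent of the scripts and of $B$, and $(T,B_T)$ determines $F\setminus\{i\}$. Its size is binomial with parameters $N-1$ and $1/2$, so $\E[1/(N-|T|)]\le2/N$. Thus the expected relative entropy of $B_i$ given $(X^j,F\setminus\{i\})$ is at most $2\delta$, on average over $i$. Apply Pinsker's inequality and Jensen's inequality.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:main}]
Since $g^j_i$ is a $[0,1]$-valued function of $X^j$ and $F\setminus\{i\}$,
\[\E[\one_{B_i=\live}\,g^j_i\mid E]\le\E[\one_{B_i=\decoy}\,g^j_i\mid E]+\Delta^j_i .\]
Also $|a_i-b_i|\le\Delta^1_i$ and $a_i\ge(1-\Delta^1_i)/2$. Substitute these in Claim~\ref{cl:embed} and average over $i$. By Claims~\ref{cl:decoy} and \ref{cl:transfer},
\[\E_iP(\neg W_i|E)\ge\epsilon/2-3\sqrt\delta-k(2+\sqrt2)\sqrt\delta\ge\epsilon/2-7k\sqrt\delta .\qedhere\]
\end{proof}

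\section{Mixed Games With Entangled Provers}\label{sec:quantum}

Fix $\G$ as in Theorem~\ref{thm:quantum}, an entangled strategy for $\G_\mix^{\otimes n}$, and an integer $1\le m\le n/2$. Take $J$ from Lemma~\ref{lem:J}, and let $i$ be uniform outside $J$. Let $R$ specify which coordinates are live, together with the verifier's coins in every coordinate that is live or belongs to $J$. Let $R_{-i}$ omit coordinate $i$.

Given $i$ and $R_{-i}$, the \emph{real procedure} of Prover $j$ is as follows. It samples its own scripts for the decoy coordinates outside $J\cup\{i\}$. It runs its strategy, receiving the questions of coordinate $i$ from outside and returning the answers of that coordinate. At the end it outputs $S^j$, its answers in $J$. Running the $k$ real procedures against the verifier of $\G_\mix$ reproduces the joint distribution of $W_J$ and $W_i$.

Let $\mathsf O$ denote the registers of all provers other than $j$, before they act.

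\begin{lemma}\label{lem:ideal}
For each $j$, $i$ and $R_{-i}$, there is an \emph{ideal procedure} for Prover $j$ that outputs $S^j$ before receiving any question, and has the following property. Run either procedure against a script $X\sim Q^j$, and consider the final state of $X$, the conversation, $S^j$ and $\mathsf O$. On average over $i$ and $R_{-i}$, the two final states are within distance $\gamma:=2r\sqrt{\ell m/n}$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:quantum}]
Replace the real procedures by ideal ones, one prover at a time. When replacing Prover $j$, we may let it act first, since its questions do not depend on the other provers. Its script has distribution $Q^j$. The rest of the experiment, including sampling the verifier's coins given that script, is a channel applied to the state in Lemma~\ref{lem:ideal}. So the ideal experiment $\hat P$ is within distance $k\gamma$ of the real one.

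In $\hat P$, the event $W_J$ is determined before coordinate $i$ is played. Given $i$, $R_{-i}$ and $S^1,\dots,S^k$, the provers hold some shared state and play $\G_\mix$ with it. They lose with probability at least $\epsilon/2$. Hence
\[\frac\epsilon2\big(P(W)-k\gamma\big)\le\frac\epsilon2\,\hat P(W_J)\le\hat P(W_J\setminus W_i)\le\frac1m+k\gamma,\]
and so $P(W)\le(2/m+3k\gamma)/\epsilon$.

Put $\lambda=n/(k^2r^2\ell)$. If $\lambda<8$, the theorem is trivial. Otherwise take $m=\lceil\lambda^{1/3}\rceil\le2\lambda^{1/3}\le n/2$. Then $k\gamma\le2\sqrt2\,\lambda^{-1/3}$, and $P(W)\le11\lambda^{-1/3}/\epsilon$.
\end{proof}

\subsection{Proof Of The Main Lemma}

Fix $j$ and write $S=S^j$. In the real procedure with $X\sim Q^j$, let $h$ be the conversation in coordinate $i$ before round $t$, and let $y$ be the question in round $t$. For fixed $i$ and $R_{-i}$, put $I_t=I(y;S\mathsf O\mid h)$.

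\begin{claim}\label{cl:qinfo}
On average over $i$ and $R_{-i}$, we have $I_t\le4\ell m/n$.
\end{claim}
\begin{proof}
Consider Prover $j$ in the repeated game. Let $H$ be its conversation in all coordinates before round $t$, and let $Y_t$ be its questions in round $t$. Given $R$ and $H$, Lemma~\ref{lem:rect} shows that the entries of $Y_t$ are independent of each other and of $\mathsf O$. The prover's later operations do not change the reduced state of $\mathsf O$. Since $S$ is classical and has at most $\ell m$ bits,
\[\sum_{i\notin J}I(Y_{t,i};S\mathsf O\mid R,H)\le I(Y_t;S\mathsf O\mid R,H)=I(Y_t;S\mid\mathsf O,R,H)\le\ell m .\]
By Lemma~\ref{lem:rect} again, $Y_{t,i}$ is independent of $H$ given $R$ and $h$. So replacing $H$ by $h$ can only decrease the $i$th term. With probability $1/2$, independently of $R_{-i}$, coordinate $i$ is a decoy, and then the decreased term is $I_t$. There are at least $n/2$ choices of $i$, and the claim follows.
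\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:ideal}]
Fix $i$ and $R_{-i}$. The prover can run the real procedure coherently by itself, with $X\sim Q^j$ and all other randomness in superposition, and with all measurements deferred. This gives a pure state on $\mathsf O$ and the prover's registers. Some of these registers hold $S$ and the conversation in coordinate $i$. Measuring them gives the distribution $p$ of the real procedure, and the same conditional states on $\mathsf O$. Let $\Psi_{s,h}$ be the state after observing $s$ and the conversation $h$. Define $\Psi_{s,h,y}$ similarly.

The ideal procedure prepares this state, measures $S$, and outputs the result $s$. When it receives a question $y$ after conversation $h$, it applies the unitary on its own registers that maximizes the overlap between the image of $\Psi_{s,h}$ and $\Psi_{s,h,y}$. If either state is undefined, it applies the identity. It then measures the register of the next answer, and returns the result.

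For $0\le t\le r$, define a hybrid experiment. Sample $s$ and the first $t$ rounds of the conversation from $p$, and prepare the corresponding state $\Psi$. Sample $X$ from $Q^j$, conditioned on consistency with those rounds. Play the remaining rounds by the ideal procedure. Hybrid 0 is the ideal procedure. Hybrid $r$ gives the final state of the real procedure, which depends on $X$ only through the questions.

Compare hybrids $t-1$ and $t$ just before the answer of round $t$ is measured. In both, $(h,y)$ has distribution $p(h,y)$, and given $(h,y)$ the script is independent of everything else. For fixed $(h,y)$:
\begin{itemize}
\item In hybrid $t-1$, we have $s\sim p(\cdot|h)$, and the state is the rotated $\Psi_{s,h}$.
\item In hybrid $t$, we have $s\sim p(\cdot|h,y)$, and the state is $\Psi_{s,h,y}$.
\end{itemize}
Let $\sigma_h$ and $\sigma_{h,y}$ be the conditional states of $S\mathsf O$ in the real procedure. By Uhlmann's theorem, applied for each $s$, the two ensembles above have fidelity $F(\sigma_h,\sigma_{h,y})$. Their distance is therefore at most $\sqrt{D(\sigma_{h,y}\Vert\sigma_h)}$, which averages to at most $\sqrt{I_t}$.

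From this point both hybrids apply the same channel. Summing over $t$, and using Claim~\ref{cl:qinfo} and Jensen's inequality, gives the bound $r\sqrt{4\ell m/n}=\gamma$.
\end{proof}

\appendix
\section{The One-Round Game}\label{app:base}

\begin{proof}[Proof of Lemma~\ref{lem:base}]
Let $q$ be the least power of 2 that is at least $36n^6/\eta^4$. The questions $u,v\in[q]$ are independent and uniform. The answers are lists $a,b\in[q]^n$. The verifier accepts if $u$ occurs in $a$, $v$ occurs in $b$, and $\Pi(a,b)=1$, for a relation $\Pi$ that we now choose.

Identify $[q]^n\times[q]^n$ with the field $\mathbb F$ of size $q^{2n}$. Fix an initial segment of $\mathbb F$, in the order of binary strings, with density $p'\in[p-\eta/4,p]$. Choose a uniformly random polynomial over $\mathbb F$ of degree less than $q^2$. Let $\Pi(a,b)=1$ if its value at $(a,b)$ lies in the segment. Any $q^2$ entries of $\Pi$ are independent with mean $p'$, and $\Pi$ has a circuit of size $\mathrm{poly}(q)$.

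In $\B^{\otimes n}$, each prover can answer every coordinate with the list of its $n$ questions. So $\val(\B^{\otimes n})$ is at least the density of $\Pi$. By Chebyshev's inequality, this density is at least $p'-\eta/2\ge p-\eta$, except with probability $1/(\eta^2|\mathbb F|)\le1/4$.

For $\B$ itself, it suffices to consider deterministic strategies in which every answer contains its question. There are at most $q^{2nq}$ of them. In each, a given list is used for at most $n$ questions. The winning probability is then a weighted average of at most $q^2$ distinct entries of $\Pi$, and the squares of the weights sum to at most $(n/q)^2$. By Hoeffding's inequality, it exceeds $p'+\eta/2$ with probability at most $\exp(-\eta^2q^2/(2n^2))$.

Since $q/\ln q\ge\sqrt q\ge6n^3/\eta^2$, this probability is at most $q^{-3nq}$. By a union bound, $\val(\B)\le p+\eta$ except with probability $q^{-nq}\le1/4$. So some $\Pi$ has both properties.
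\end{proof}

\end{document}
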